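\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Mut}{Mut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\divi}{div}
\newcommand{\defit}[1]{\textsf{#1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
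\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\setlist[enumerate,1]{label=\textup{(}\arabic*\textup{)}}

\title{On the Abelianization of the Symplectic Cremona Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the group of birational symplectomorphisms of the standard complex symplectic torus of dimension at least four has the additive group $\CC$ as a quotient. Hence it is neither simple nor perfect, and it is not generated by elements of finite order. In dimension two it is perfect and generated by such elements. The quotient comes from counting, in the tropical reductions of a rational function, the height-1 primes that are common to all Laurent charts. Its kernel contains the mutations, and we also characterize the products of mutations: a map is such a product if and only if it is reached inside a single cluster algebra, which is read off from its exceptional divisors.
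\end{abstract}

\section*{Introduction}

Let $\omega=\sum_{i=1}^d\dlog p_i\wedge\dlog q_i$ be the standard symplectic form on the torus $(\CC^\times)^{2d}$. The birational transformations that preserve $\omega$ form the \emph{symplectic Cremona group} $\Symp_d$. It contains the translations, the monomial maps in $\Sp_{2d}(\ZZ)$, and the mutation $q_1\mapsto q_1/(1+p_1)$, from which cluster varieties are glued \cite{FZ02,GHK15}. In dimension two, Blanc \cite{Bla13} confirmed a conjecture of Usnich \cite{Usn06} by proving that these maps generate the group. It follows that $\Symp_1$ is perfect and generated by elements of finite order.

Whether a group of birational transformations is simple is a classical problem. The full Cremona group was shown not to be simple by Cantat and Lamy \cite{CL13} in the plane, and by Blanc, Lamy, and Zimmermann \cite{BLZ21} in higher dimension. In dimension at least four, torsion-free quotients were found by Lin and Shinder \cite{LS24} and by Blanc, Schneider, and Yasinsky \cite{BSY22}. The closest earlier result is due to Loginov and Zhang \cite{LZ24}, who proved that in dimension at least four the subgroup preserving the toric volume form is not simple. Like Lin and Shinder, they record the birational types of contracted divisors. A divisor of the torus contracted by a symplectic map is always rational (see Theorem~\ref{thm:primes}), so these types carry no information here. As far as we know, it has remained open whether $\Symp_d$ is simple, or even perfect, for $d\ge2$.

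In this paper we answer both questions in the negative. For every $d\ge 2$ we construct a surjective homomorphism $\Symp_d\to(\CC,+)$ (see Theorem~\ref{thm:main}). Thus $\Symp_d$ is perfect only for $d=1$, and the same holds for generation by elements of finite order. Moreover, for $d\ge2$ it is not the normal closure of the mutations and countably many further elements (see Corollary~\ref{cor:main}).

Our starting point is the way in which Pompili \cite[Section 3]{Pom23} computes class groups of upper cluster algebras. There every height-1 prime is located in one of finitely many Laurent polynomial rings, and the primes missing from the initial ring are counted by the irreducible factors of the exchange polynomials. We compare the height-1 primes of \emph{all} the Laurent rings in the orbit of $\Symp_d$. A prime that is missing from one of these charts is again cut out by an exchange binomial. The remaining primes belong to every chart, and we call them \emph{permanent}. Counting permanent factors in the reductions of a function modulo a valuation of $\CC$ gives an invariant homomorphism $\rho$ from the multiplicative group of the function field to $\ZZ$. A derivation of $\CC$ attaches a closed 1-form to every symplectic map, and our homomorphism is the value of $\rho$ on that form.

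Several ingredients have known ancestors. Theorem~\ref{thm:primes} is a symplectic form of the description of divisors of discrepancy zero in \cite[Section 2]{Cor23}; see also \cite{GHK15,HK18}. Lemma~\ref{lem:reduction} expresses the invariance of the skeleton of Kontsevich and Soibelman \cite{KS06}, and integration over tropical points against the Euler characteristic is familiar from \cite{HK06}. The maps on which we evaluate the homomorphism are modelled on the Donaldson--Thomas transformation \cite{GS18} of the Markov quiver, which Zhou \cite{Zho20} used to produce two inequivalent cluster structures on one variety. We verify from scratch what we need about them.

The kernel of the homomorphism contains the subgroup generated by translations, monomial maps, and mutations, and we describe this subgroup exactly. The exceptional divisors of a map $\phi$ define a finite seed, and $\phi$ is a product of arbitrary mutations if and only if it is reached by mutating this one seed (see Theorem~\ref{thm:criterion}). For surfaces, results of this kind were obtained by Hacking and Keating \cite{HK22} and by Lutz \cite{Lut21}. Our proof works in every dimension and rests on a theorem of Cao and Li \cite{CL20}.

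Section~\ref{sec1} collects background material. In Section~\ref{sec2} we classify the height-1 primes of charts and exhibit a permanent one. Section~\ref{sec3} constructs $\rho$, and Section~\ref{sec4} proves the main theorem. Section~\ref{sec5}, which depends only on Sections~\ref{sec1} and~\ref{sec2}, treats products of mutations.

\subsection*{Notations and assumptions}
The letter $K$ stands for an algebraically closed field of characteristic zero. We put $L_0=K[p_1^{\pm1},q_1^{\pm1},\dots,p_d^{\pm1},q_d^{\pm1}]$ and write $F$ for its quotient field. The variables are also denoted by $z_1,\dots,z_{2d}$, and their monomials by $z^m$. The field $F$ carries the Poisson bracket with $\{p_i,q_j\}=\delta_{ij}p_iq_j$ and $\{p_i,p_j\}=\{q_i,q_j\}=0$. We regard $\Symp_d(K)$ as the group of $K$-automorphisms of $F$ that preserve this bracket or, equivalently, the form $\omega$. Height-1 primes are identified with their normalized valuations, and $\XX(L)$ is the set of those of a ring $L$. We write $[b]_+=\max(b,0)$ and $\NN=\{1,2,\dots\}$.

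\section{Preliminaries}\label{sec1}

\subsection{Charts and mutations}

\begin{definition}[Charts]
A \defit{chart} is a subring $L=\phi(L_0)$ of $F$ with $\phi\in\Symp_d(K)$. The images of the $p_i,q_i$ under any such $\phi$ are called \defit{coordinates} on $L$.
\end{definition}

For $a,b\in L^\times$, the element $\langle a,b\rangle=\{a,b\}/ab$ is an integer. This defines a unimodular alternating form on the lattice $L^\times/K^\times$. A unit is \defit{primitive} if its class in this lattice is primitive. Every primitive unit $y$ is the coordinate $p_1$ in some system of coordinates on $L$, so $1+y$ is a prime element of $L$. Two such primes $1+y$ and $1+y'$ are associated only if $y'=y^{\pm1}$.

\begin{definition}[Mutations]
Let $y$ be a primitive unit of a chart $L$. The \defit{mutation} $\mu_y\in\Symp_d(K)$ is given by
\[\mu_y(a)=a(1+y)^{-\langle y,a\rangle}\qquad(a\in L^\times).\]
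We denote by $\Mut_d(K)$ the subgroup generated by $\mu_{p_1}$ and the stabilizer $(K^\times)^{2d}\rtimes\Sp_{2d}(\ZZ)$ of $L_0$.
\end{definition}

In coordinates with $p_1=y$, the map $\mu_y$ divides $q_1$ by $1+p_1$ and fixes the other coordinates. The unit $y$ is primitive in $\mu_yL$ as well, and $L$ and $\mu_yL$ have the same localization at $1+y$. For either sign $\epsilon$, the map
\begin{equation}\label{eq:tau}
\tau_\epsilon\colon L^\times\to(\mu_yL)^\times,\qquad a\mapsto a(1+y^\epsilon)^{-\langle y,a\rangle},
\end{equation}
is an isomorphism that preserves the pairing. Indeed, $\tau_1=\mu_y$ and $\tau_{-1}(a)=\mu_y(ay^{\langle y,a\rangle})$. It follows that $\mu_{y^{-1}}\mu_yL=L$. Since $\phi(\mu_yL)=\mu_{\phi(y)}\phi(L)$, a map $\phi$ lies in $\Mut_d(K)$ if and only if $\phi(L_0)$ can be reached from $L_0$ by finitely many steps $L\mapsto\mu_yL$.

\subsection{Closed forms}
There is an $F$-linear bijection $\eta\mapsto X_\eta$ from $\Omega^1_{F/K}$ to the $K$-derivations of $F$ with $X_{df}=\{f,\cdot\,\}$. It commutes with the action of $\Symp_d(K)$, and $X_\eta$ is a derivation of the bracket if and only if $\eta$ is closed. The next lemma is classical.

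\begin{lemma}\label{lem:forms}
The map $c\otimes f\mapsto c\dlog f$ is an isomorphism from $K\otimes_\ZZ(F^\times/K^\times)$ onto the space of closed forms in $\Omega^1_{F/K}$ modulo exact forms.
\end{lemma}

\begin{proof}
The group $F^\times/K^\times$ is free on the irreducible polynomials $f$. The form $\dlog f$ has a simple pole along $f$, whereas an exact form never does. This gives injectivity.

Let $\sum A_j\,dz_j$ be closed. Partial fractions in $z_1$ give
\[A_1=\frac{\partial g}{\partial z_1}+\sum_l \frac{c_l}{z_1-r_l},\]
with $g\in F$ and $c_l,r_l$ algebraic over $K(z_2,\dots,z_{2d})$. For $j>1$, the residue of $\partial A_1/\partial z_j=\partial A_j/\partial z_1$ at $r_l$ equals both $\partial c_l/\partial z_j$ and $0$. Hence $c_l\in K$, and conjugate poles have equal residues. After subtracting $dg$ and a $K$-linear combination of forms $\dlog f$, we may therefore assume $A_1=0$. Then the $A_j$ do not depend on $z_1$, and we conclude by induction on the number of variables.
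\end{proof}

\subsection{Euler characteristics}
A subset of $\QQ^n$ is \defit{semilinear} if it is a finite Boolean combination of rational half-spaces. Such sets have an Euler characteristic $\chi\in\ZZ$. It is additive on disjoint unions, invariant under bijections with semilinear graph, and satisfies $\chi(\QQ^e)=(-1)^e$ \cite[Chapter 4, \S2]{vdD98}. If $g\colon\QQ^n\to\ZZ$ has finitely many values and semilinear fibres, we put $\int g\,d\chi=\sum_j j\,\chi(g^{-1}(j))$. This is additive in $g$.

\subsection{Cluster algebras}
The following facts are used only in Section~\ref{sec5}. Let $(b_{ij})_{i,j\in I}$ be a skew-symmetric integer matrix, and consider its cluster algebra with initial variables $X_i$ and principal coefficients $Y_i$ \cite{FZ07}. Mutating along a finite sequence $s$ in $I$ gives cluster variables $X_{i;s}$, a matrix $(b_{ij;s})$, and Laurent monomials $Y_{i;s}$ in the $Y_i$. Put $\hat Y_{k;s}=Y_{k;s}\prod_iX_{i;s}^{b_{ik;s}}$. We drop $s$ when we describe a single mutation.

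\begin{theorem}\label{thm:cluster}
\leavevmode
\begin{enumerate}
\item Every cluster variable is a Laurent polynomial in the $Y_i$ and the variables of any given cluster \cite{FZ02}.
\item Under mutation at $k$ one has $\hat Y_k'=\hat Y_k^{-1}$ and $\hat Y_i'=\hat Y_i\hat Y_k^{[b_{ki}]_+}(1+\hat Y_k)^{-b_{ki}}$ for $i\ne k$ \cite[Proposition 3.9]{FZ07}. By sign-coherence \cite{DWZ10}, there is a sign $\epsilon$ such that $X_kX_k'=(1+\hat Y_k^\epsilon)\prod_iX_i^{[-\epsilon b_{ik}]_+}$.
\item A cluster variable whose expansion in some cluster has a single term belongs to that cluster.
\item The seeds whose clusters contain a given set of cluster variables form a connected subgraph of the exchange graph \cite[Section 6]{CL20}.
\end{enumerate}
\end{theorem}

Part (3) holds because the exponents of the cluster variables in such a term are non-negative \cite[Lemma 5.2]{CKQ22}, and cluster variables are pairwise non-associated atoms \cite[Theorem 1.3]{GLS13}.

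\section{Height-1 Primes of Charts}\label{sec2}

Let $\mathcal V$ be the union of the sets $\XX(L)$ over all charts $L$. For $v\in\mathcal V$ we write $\OO_v$ for the valuation ring and $\kappa(v)$ for the residue field.

Let $y$ be a primitive unit of $L$ and $h\ge0$. We denote by $v_{L,y,h}\in\XX(\mu_y^hL)$ the valuation of the prime element $1+y$ of the chart $\mu_y^hL$. It satisfies
\[v_{L,y,h}(1+y)=1,\qquad v_{L,y,h}(a)=h\langle y,a\rangle\quad(a\in L^\times).\]
These valuations account for all the primes that are missing from $L$.

\begin{theorem}\label{thm:primes}
Let $v\in\mathcal V$ and let $L$ be a chart.
\begin{enumerate}
\item If $v$ vanishes on $L^\times$, then $v\in\XX(L)$.
\item Otherwise $v=v_{L,y,h}$ for a primitive unit $y$ and some $h\in\NN$. The pair $(y,h)$ is determined by the conditions $v(1+y)>0$ and $v(a)=h\langle y,a\rangle$ for $a\in L^\times$.
\end{enumerate}
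\end{theorem}

\begin{proof}
Let $\varpi$ be a uniformizer. The ring $\OO_v$ is a localization of some chart. Hence $\Omega=\Omega^1_{\OO_v/K}$ is free of rank $2d$ and has a basis containing $d\varpi$. Moreover, $\omega\in\Lambda^2\Omega$, and $\omega^d$ generates $\Lambda^{2d}\Omega$. The space $\Omega^1_{\kappa(v)/K}=\Omega/(\varpi\Omega+\OO_v\,d\varpi)$ has dimension $2d-1$.

(1) Let $p_i,q_i$ be coordinates on $L$. The forms $\dlog p_i,\dlog q_i$ lie in $\Omega$, and their product is a non-zero constant multiple of $\omega^d$. So they are a basis of $\Omega$, and their images span $\Omega^1_{\kappa(v)/K}$. The image of $L$ in $\kappa(v)$ therefore has transcendence degree $2d-1$. Thus $v$ is centred on a height-1 prime of $L$, and it is the valuation of that prime.

(2) By unimodularity, $v(a)=h\langle y,a\rangle$ on $L^\times$ for a unique $h\in\NN$ and a primitive unit $y$, which is unique up to a constant. Choose coordinates with $p_1=y$. Then $v(q_1)=h$, and the other coordinates are units of $\OO_v$. Hence
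\[\omega\equiv h\dlog y\wedge\frac{d\varpi}{\varpi}\pmod{\Lambda^2\Omega}.\]
As $\omega\in\Lambda^2\Omega$, we get $dy\in\varpi\Omega+\OO_v\,d\varpi$. So the residue of $y$ has differential zero, and it lies in $K^\times$. There is exactly one way to rescale $y$ so that this residue is $-1$, and we do so.

Put $r=v(1+y)\ge1$ and $g=q_1^r(1+y)^{-h}\in\OO_v^\times$. Then
\[\dlog y\wedge\dlog q_1=\frac1{ry}\,d(1+y)\wedge\dlog g,\qquad d(1+y)\in\varpi^{r-1}\Omega .\]
Thus $\omega^d\in\varpi^{r-1}\Lambda^{2d}\Omega$, which forces $r=1$. Now $v$ vanishes on the coordinates $y,g,p_2,\dots,q_d$ of $\mu_y^hL$. By (1) it belongs to $\XX(\mu_y^hL)$, and it is positive on $1+y$.
\end{proof}

\begin{definition}[Permanent primes]
A valuation $v\in\mathcal V$ is \defit{permanent} if $v\in\XX(L)$ for every chart $L$. For $f\in F^\times$ we put
\[\ell(f)=\sum_{v\text{ permanent}}v(f).\]
\end{definition}

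The sum is finite, because the permanent valuations belong to $\XX(L_0)$. The group $\Symp_d(K)$ permutes them, so $\ell\colon F^\times\to\ZZ$ is an invariant homomorphism. It vanishes on the units of every chart. If $y$ is a primitive unit and $\langle y,a\rangle=1$, then $1+y=a/\mu_y(a)$, and hence
\begin{equation}\label{eq:binomial}
\ell(1+y)=0 .
\end{equation}

\begin{proposition}\label{prop:permanent}
Let $d\ge2$ and $P=1+p_1+p_1q_1^2p_2$. Then $P$ is a prime element of $L_0$ whose valuation is permanent. In particular, $\ell(P)=1$.
\end{proposition}

\begin{proof}
Let $v\in\mathcal V$ have uniformizer $\varpi$. The ring $\OO_v$ is closed under the bracket, and $\{\varpi,\cdot\,\}$ preserves its maximal ideal. We obtain a derivation of $\kappa(v)$, which changes by a non-zero factor when $\varpi$ is changed. Its kernel $C(v)$ is thus a subfield that depends only on $v$.

Suppose that $v$ is not permanent. By Theorem~\ref{thm:primes}, it is the valuation of $1+p_1$ for suitable coordinates on some chart. In these coordinates $\kappa(v)=K(q_1,p_2,\dots,q_d)$, and the derivation is $-q_1\,\partial/\partial q_1$. Hence $\kappa(v)=C(v)(q_1)$ is a rational function field over $C(v)$.

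The polynomial $P$ is linear in $p_1$ with coprime coefficients, so it is prime. Let $v$ now be its valuation, and put $a=p_2$ and $b=p_1q_2^2$. The elements $a$, $b$, and $p_i,q_i$ for $i\ge3$ have zero bracket with $p_1$ and with $q_1^2p_2$, hence with $P$. Together with $q_1,q_2$ they form a basis of $L_0^\times/K^\times$, and
\[q_2^2P=ab\,q_1^2+q_2^2+b .\]
So $\kappa(v)$ is the function field of the smooth conic $abX^2+Y^2+bZ^2=0$ over $C=K(a,b,p_3,\dots,q_d)$, and $C\subseteq C(v)$. The derivation is non-zero, since $\{P,q_1\}\equiv-q_1$ modulo $P$. Hence $C(v)$ is algebraic over $C$. As $C$ is algebraically closed in $\kappa(v)$, we get $C(v)=C$.

Consider the valuation $C^\times\to\ZZ^2$ given by the lexicographic order of vanishing in $a$ and $b$. The non-zero terms among $abX^2$, $Y^2$, $bZ^2$ have pairwise different values modulo $2\ZZ^2$. So the conic has no $C$-point, and $\kappa(v)$ is not a rational function field over $C(v)$. Therefore $v$ is permanent.
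\end{proof}

\section{An Invariant of Rational Functions}\label{sec3}

In this section and the next, we assume that $K$ is not algebraic over $\QQ$. Choose a transcendence basis of $K$ over $\QQ$ and a member $t$ of it. Let $k\subset K$ be the algebraic closure of the field generated by the other members, so that $K$ is algebraic over $k(t)$. We extend the $t$-adic valuation to a valuation $\nu\colon K^\times\to\QQ$, whose residue field is $k$. We also fix compatible roots $t^\gamma$ for $\gamma\in\QQ$. Let $\bar F=k(z_1,\dots,z_{2d})$. Section~\ref{sec2} applies to $\bar F$ and provides a homomorphism $\ell\colon\bar F^\times\to\ZZ$.

For $w\in\QQ^{2d}$, let $\nu_w$ be the valuation of $F$ with
\[\nu_w\Bigl(\sum c_mz^m\Bigr)=\min_m\bigl(\nu(c_m)+w\cdot m\bigr).\]
We identify its residue field with $\bar F$ by sending the residue of $t^{-w_i}z_i$ to $z_i$. Let $\ini_w(f)$ be the residue of $t^{-\nu_w(f)}f$. Then $\ini_w\colon F^\times\to\bar F^\times$ is a homomorphism. If $f$ is a Laurent polynomial, $\ini_w(f)$ depends only on the set of terms at which the minimum is attained. Hence, for every $f\in F^\times$, the map $w\mapsto\ini_w(f)$ has finitely many values and semilinear fibres.

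\begin{definition}
For $f\in F^\times$ we put
\[\rho(f)=\int_{\QQ^{2d}}\ell(\ini_wf)\,d\chi(w).\]
\end{definition}

\begin{lemma}\label{lem:reduction}
Let $\phi\in\Symp_d(K)$. There are a semilinear bijection $w\mapsto w'$ of $\QQ^{2d}$ and elements $\phi_w\in\Symp_d(k)$ such that
\[\ini_w(\phi f)=\phi_w(\ini_{w'}f)\qquad\text{for all } f\in F^\times .\]
\end{lemma}

\begin{proof}
Put $w'_i=\nu_w(\phi z_i)$. This is a semilinear function of $w$. Let $\bar f_i\in\bar F^\times$ be the residue of $t^{-w_i'}\phi(z_i)$.

The derivations $z_j\,\partial/\partial z_j$ preserve the valuation ring of $\nu_w$ and its maximal ideal, and they induce the corresponding derivations of $\bar F$. The bracket is an integral bilinear expression in these derivations, so it commutes with taking residues. Thus $\{\bar f_i,\bar f_j\}=\langle z_i,z_j\rangle\bar f_i\bar f_j$. The matrix of these brackets is invertible, so the $\bar f_i$ are algebraically independent over $k$. Let $\phi_w$ be the Poisson embedding of $\bar F$ into itself with $z_i\mapsto\bar f_i$.

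By algebraic independence, the terms of lowest value cannot cancel when we apply $\phi$ to a Laurent polynomial $f$. Hence $\nu_w(\phi f)=\nu_{w'}(f)$ and $\ini_w(\phi f)=\phi_w(\ini_{w'}f)$, and both equalities extend to $F^\times$. In particular, the automorphism $\phi$ maps the valuation ring of $\nu_{w'}$ onto that of $\nu_w$, so $\phi_w$ is surjective. Finally, the same construction for $\phi^{-1}$ gives the inverse of $w\mapsto w'$.
\end{proof}

\begin{theorem}\label{thm:rho}
The map $\rho\colon F^\times\to\ZZ$ is a $\Symp_d(K)$-invariant homomorphism that vanishes on $L_0^\times$. If $d\ge2$, then $\rho(P)=1$ for $P=1+p_1+p_1q_1^2p_2$.
\end{theorem}

\begin{proof}
Additivity is clear, and $\ini_w$ sends monomials to monomials. By Lemma~\ref{lem:reduction} and the invariance of $\ell$, we have $\ell(\ini_w\phi f)=\ell(\ini_{w'}f)$. The invariance of $\chi$ then gives $\rho(\phi f)=\rho(f)$.

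Write $P=1+y_1+y_1y_2$ with $y_1=p_1$ and $y_2=q_1^2p_2$. On the subspace where $\nu_w(y_1)=\nu_w(y_2)=0$ we have $\ini_wP=P$, so $\ell(\ini_wP)=1$ by Proposition~\ref{prop:permanent}. Elsewhere $\ini_wP$ is a monomial or one of $1+y_1$, $1+y_1y_2$, $y_1(1+y_2)$. Since $y_1$, $y_1y_2$, and $y_2$ are primitive, \eqref{eq:binomial} gives $\ell(\ini_wP)=0$ there. Hence $\rho(P)=\chi(\QQ^{2d-2})=1$.
\end{proof}

\section{Abelian Quotients of the Symplectic Cremona Group}\label{sec4}

By Lemma~\ref{lem:forms}, there is a unique $K$-linear functional on closed 1-forms that vanishes on exact forms and sends $\dlog f$ to $\rho(f)$. It is $\Symp_d(K)$-invariant, and we denote it again by $\rho$.

Let $\partial$ be the $k$-derivation of $K$ that extends $d/dt$. We extend it to $F$ by $\partial z_i=0$, so that it is also a derivation of the bracket. For $\phi\in\Symp_d(K)$, the difference $\phi\partial\phi^{-1}-\partial$ is a $K$-linear derivation of the product and of the bracket. Hence
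\[\phi\partial\phi^{-1}-\partial=X_{\eta_\phi}\]
for a unique closed form $\eta_\phi$. We define $\Theta(\phi)=\rho(\eta_\phi)\in K$.

\begin{proposition}\label{prop:theta}
The map $\Theta\colon\Symp_d(K)\to(K,+)$ is a homomorphism, and it vanishes on $\Mut_d(K)$.
\end{proposition}

\begin{proof}
The definition gives $\eta_{\phi\psi}=\eta_\phi+\phi(\eta_\psi)$, and $\rho$ is invariant. So $\Theta$ is a homomorphism.

The mutation $\mu_{p_1}$ commutes with $\partial$, whence $\Theta(\mu_{p_1})=0$. If $\phi(L_0)=L_0$, then $\phi(z_i)=c_iz^{m_i}$ with $c_i\in K^\times$, and $X_{\eta_\phi}$ multiplies this element by $-\partial c_i/c_i$. Thus $\eta_\phi$ is a $K$-linear combination of the forms $\dlog z_j$, and $\Theta(\phi)=0$.
\end{proof}

To show that $\Theta$ is not zero, we need some polynomial identities. Equip $\ZZ[y_1,y_2,y_3]$ with the bracket $\{y_i,y_{i+1}\}=2y_iy_{i+1}$, where indices are taken modulo $3$. Put $\theta_i=y_i\,\partial/\partial y_i$ and
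\[\lambda=y_1y_2y_3,\qquad\delta=1-\lambda,\qquad P_i=1+y_i+y_iy_{i+1},\qquad G_i=\delta^2+y_iP_{i+1}^2 .\]

\begin{lemma}\label{lem:identities}
For all $i,j$ we have
\begin{enumerate}
\item $P_i-y_iP_{i+1}=\delta$;
\item $P_{i+1}G_{i+2}-y_{i+2}P_iG_i=\delta G_{i+1}$;
\item $G_i\,\theta_iG_j-G_j\,\theta_jG_i+\{G_i,G_j\}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2) we may take $i=1$. Using (1) repeatedly, we get
\begin{align*}
P_2G_3-y_3P_1G_1&=\delta^2(P_2-y_3P_1)+y_3P_1P_2(P_1-y_1P_2)\\
&=\delta\bigl(\delta P_2+(P_3-\delta)(P_2-\delta)\bigr)=\delta(\delta^2+y_2P_3^2).
\end{align*}

The left side of (3) is alternating in $i,j$, so by cyclic symmetry we may take $(i,j)=(1,2)$. Put $U=P_2$, $V=P_3$, and $W=y_2y_3V$. By (1),
\[y_2V=U-\delta,\qquad W=UV-U-V+\delta,\qquad G_2=\delta^2+(U-\delta)V .\]
The element $\lambda$ has zero bracket with every $y_i$, and $\theta_i\delta=-\lambda$. Direct differentiation gives
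\begin{gather*}
\theta_1G_2=2\lambda(V-\delta),\qquad\theta_2G_1=2y_1U(U-1)-2\lambda\delta,\\
\{y_1,V\}=-2y_1(V-1),\qquad\{U,y_2\}=-2y_2^2y_3,\qquad\{U,V\}=2W .
\end{gather*}
Consequently
\begin{align*}
\{G_1,G_2\}=\{y_1U^2,y_2V^2\}&=2y_1y_2UV(2U-UV+2W)\\
&=2y_1U(U-\delta)(UV-2V+2\delta).
\end{align*}
Half of the left side of (3) is therefore
\begin{multline*}
\lambda(V-\delta)(\delta^2+y_1U^2)-\bigl(y_1U(U-1)-\lambda\delta\bigr)\bigl(\delta^2+(U-\delta)V\bigr)\\
+y_1U(U-\delta)(UV-2V+2\delta).
\end{multline*}
The terms without the factor $y_1U$ add up to $\lambda\delta UV$. Since $\lambda=1-\delta$, the coefficient of $y_1U$ is $-\delta(UV-U-V+\delta)=-\delta W$. The total is $\delta U(\lambda V-y_1W)=0$.
\end{proof}

Now let $d\ge2$ and fix a constant $\lambda\in K\setminus\{0,1\}$. We evaluate the polynomials above at
\[y_1=p_1,\qquad y_2=q_1^2p_2,\qquad y_3=\lambda/(y_1y_2).\]
This respects the brackets, because $\langle y_i,y_{i+1}\rangle=2$. The values of the $G_i$ are non-zero. An expression such as $\theta_iG_j$ is computed in $\ZZ[y_1,y_2,y_3]$ and evaluated afterwards.

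\begin{proposition}\label{prop:markov}
There is an element $\phi_\lambda\in\Symp_d(K)$ with
\[\phi_\lambda(a)=a\prod_{i=1}^3G_i^{-\langle y_i,a\rangle}\qquad(a\in L_0^\times),\]
and $\eta_{\phi_\lambda}=(\partial\lambda/\lambda)\dlog G_3$.
\end{proposition}

Explicitly, $\phi_\lambda$ sends $(p_1,q_1,p_2,q_2)$ to $(p_1G_2^2/G_3^2,\ q_1G_3/G_1,\ p_2,\ q_2G_3/G_2)$ and fixes the other variables.

\begin{proof}
Write $\phi=\phi_\lambda$. For $a,b\in L_0^\times$ put $\alpha_i=\langle y_i,a\rangle$ and $\beta_i=\langle y_i,b\rangle$. The chain rule gives $\{G_j,a\}=a\sum_i\alpha_i\theta_iG_j$. Hence
\[\frac{\{\phi a,\phi b\}}{\phi(a)\phi(b)}=\langle a,b\rangle+\sum_{i,j}\alpha_i\beta_j\Bigl(\frac{\theta_iG_j}{G_j}-\frac{\theta_jG_i}{G_i}+\frac{\{G_i,G_j\}}{G_iG_j}\Bigr)=\langle a,b\rangle\]
by Lemma~\ref{lem:identities}(3). The brackets of the $\phi(z_i)$ thus form an invertible matrix. So the $\phi(z_i)$ are algebraically independent, and $\phi$ extends to a Poisson embedding of $F$ into itself.

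We show that $\phi$ is onto. The elements
\[y_i^*=\phi(y_i)^{-1}=\frac{G_{i+2}^2}{y_iG_{i+1}^2}\in\phi(F)\]
have product $\lambda^{-1}$. Put $Z_i=P_iG_i/(y_iy_{i+1}G_{i+1})$. By Lemma~\ref{lem:identities}(2),
\[Z_i-y_i^*Z_{i+1}=\frac{y_{i+2}P_iG_i-P_{i+1}G_{i+2}}{\lambda G_{i+1}}=1-\lambda^{-1}.\]
This linear system for the $Z_i$ has determinant $1-\lambda^{-1}\ne0$. By Lemma~\ref{lem:identities}(1) it is also solved by the $P_i(y^*)$, so $Z_i=P_i(y^*)$. It follows that
\[G_i(y^*)=(1-\lambda^{-1})^2+y_i^*Z_{i+1}^2=\lambda^{-2}\bigl(\delta^2+y_iP_{i+1}^2\bigr)=\lambda^{-2}G_i .\]
Therefore $G_i\in\phi(F)$, and then $a=\phi(a)\prod_iG_i^{\alpha_i}\in\phi(F)$ for every $a\in L_0^\times$.

It remains to compute $\eta_\phi$. We have $\partial y_1=\partial y_2=0$ and $\partial y_3=(\partial\lambda/\lambda)y_3$, so $\partial G_i=(\partial\lambda/\lambda)\theta_3G_i$. For $a=z_j$ this gives
\[X_{\eta_\phi}(\phi a)=-\partial(\phi a)=\frac{\partial\lambda}{\lambda}\,\phi(a)\sum_i\alpha_i\frac{\theta_3G_i}{G_i}.\]
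On the other hand, by Lemma~\ref{lem:identities}(3),
\[\frac{\{G_3,\phi a\}}{G_3}=\phi(a)\sum_i\alpha_i\Bigl(\frac{\theta_iG_3}{G_3}-\frac{\{G_3,G_i\}}{G_3G_i}\Bigr)=\phi(a)\sum_i\alpha_i\frac{\theta_3G_i}{G_i}.\]
The elements $\phi(z_j)$ generate $F$ over $K$, and the claim follows.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $K$ be an algebraically closed field of characteristic zero that is not algebraic over $\QQ$, and let $d\ge2$. Then
\[\Theta(\phi_\lambda)=2\,\partial\lambda/\lambda\qquad\text{for all }\lambda\ne1\text{ with }\nu(1-\lambda)>0 .\]
Consequently, there is a surjective homomorphism $\Symp_d(K)\to(K,+)$ whose kernel contains $\Mut_d(K)$.
\end{theorem}

\begin{proof}
The polynomial $P_1$ evaluates to the element $P$ of Theorem~\ref{thm:rho}, and
\[y_1y_2G_3=\delta^2y_1y_2+\lambda P^2 .\]
Both $1$ and $y_1y_2$ are terms of $P$, and $\nu(\delta)>0$. So for every $w$,
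\[\nu_w(\delta^2y_1y_2)>\nu_w(1)+\nu_w(y_1y_2)\ge2\nu_w(P).\]
Since $\lambda$ has residue $1$, we get $\ini_w(y_1y_2G_3)=(\ini_wP)^2$. Hence $\rho(G_3)=2\rho(P)=2$, and the formula follows from Proposition~\ref{prop:markov}.

The elements $\lambda$ with $\nu(1-\lambda)>0$ form a divisible subgroup of $K^\times$. Indeed, an $n$-th root of $\lambda$ has residue $1$ after division by a root of unity. So the corresponding values $2\,\partial\lambda/\lambda$ form a $\QQ$-subspace $E$ of $K$, which is contained in the image of $\Theta$. It contains the elements $2c/(1+ct)$ for $c\in k^\times$, and these are linearly independent because their poles are distinct. Thus $\dim_\QQ E=|k|=|K|=\dim_\QQ K$. Composing $\Theta$ with a $\QQ$-linear projection $K\to E$ and an isomorphism $E\cong K$ gives the required homomorphism.
\end{proof}

Over the complex numbers, the theorem separates dimension two from all higher dimensions.

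\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item The group $\Symp_1(\CC)$ is perfect and generated by elements of finite order.
\item For $d\ge2$, the group $\Symp_d(\CC)$ is not perfect, not simple, and not generated by elements of finite order. It is not the normal closure of $\Mut_d(\CC)$ and a set of cardinality smaller than the continuum.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By \cite[Theorem 1]{Bla13}, the group is generated by the translations and the three maps sending $(x,y)$ to
\[R(x,y)=(1/y,\,x),\qquad S(x,y)=(y/x,\,1/x),\qquad T(x,y)=(y,\,(y+1)/x).\]
They satisfy $R^4=S^3=T^5=1$ and $TST=R$, so they vanish in the abelianization. The involution $R^2$ inverts the translations, and every translation is the square of a translation. Hence every translation is a commutator and a product of two involutions.

(2) The group $(\CC,+)$ is abelian, torsion-free, and not simple, and each of its generating sets has the cardinality of the continuum. Now apply Theorem~\ref{thm:main}.
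\end{proof}

\begin{remark}
The value $\Theta(\phi_\lambda)$ does not depend on $d$. If it is non-zero, $\phi_\lambda$ therefore stays outside the commutator subgroup however many variables are added. We do not determine the whole abelianization. Our argument also does not apply to $K=\overline{\QQ}$, which has no non-zero derivation.
\end{remark}

\section{Products of Mutations}\label{sec5}

We now describe the subgroup $\Mut_d(K)$. Here $K$ is again any algebraically closed field of characteristic zero.

\begin{definition}[Seeds]
A \defit{seed} on a chart $L$ is a finite family $\Sigma=(y_i,h_i)_{i\in I}$ of distinct pairs, where $y_i$ is a primitive unit of $L$ and $h_i\in\NN$. With every pair $(y,h)$ with $h>1$, it is required to contain $(y,h-1)$. We put $b_{ij}=\langle y_i,y_j\rangle$, $v_i=v_{L,y_i,h_i}$, and
\[\DD(\Sigma)=\XX(L)\cup\{v_i\mid i\in I\},\qquad\Delta_i=\sum_{y_j=y_i,\ h_j\ge h_i}v_j .\]
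For $f\in F^\times$ we write $\divi f=\sum_{v\in\DD(\Sigma)}v(f)\,v$.
\end{definition}

By Theorem~\ref{thm:primes}, the $v_i$ are distinct and do not lie in $\XX(L)$. The valuations in $\DD(\Sigma)$ cut out the ring $L\cap\bigcap_i\mu_{y_i}^{h_i}L$, the analogue of the starfish intersection in \cite{Pom23}. Since $v_j$ occurs in exactly $h_j$ of the divisors $\Delta_i$, we have
\begin{equation}\label{eq:divunit}
\divi a=\sum_i\langle y_i,a\rangle\Delta_i\qquad(a\in L^\times).
\end{equation}

\defit{Mutation} at $k\in I$ replaces $L$ by $L'=\mu_{y_k}L$, the unit $y_k$ by $y_k'=y_k^{-1}$, and $y_i$ for $i\ne k$ by
\begin{equation}\label{eq:ymut}
y_i'=y_iy_k^{[b_{ki}]_+}(1+y_k)^{-b_{ki}}=\tau_\epsilon\bigl(y_iy_k^{[\epsilon b_{ki}]_+}\bigr).
\end{equation}
Here $\tau_\epsilon$ is the map \eqref{eq:tau} for $y_k$, with either sign. The $y_i'$ are primitive units of $L'$, and their pairings form the mutated matrix. A finite sequence $s$ in $I$ thus gives a chart $L_s$ with units $y_{i;s}$. We call the $L_s$ the \defit{cluster charts} of $\Sigma$.

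The mutation at $k$ is \defit{admissible} if $h_k=1$. In that case we put $h_k'=1$. For $i\ne k$ we put $h_i'=h_i\mp1$ if $y_i=y_k^{\pm1}$, and $h_i'=h_i$ otherwise. The rule \eqref{eq:ymut} is injective on primitive units and fixes $y_k^{\pm1}$. So we obtain a seed $\Sigma'$ on $L'$, and a second mutation at $k$ restores $\Sigma$.

\begin{lemma}\label{lem:divisors}
An admissible mutation at $k$ satisfies $\DD(\Sigma')=\DD(\Sigma)$ and $\Delta_i'=\Delta_i$ for $i\ne k$. Moreover, for either sign $\epsilon$,
\[\Delta_k+\Delta_k'=\divi(1+y_k^\epsilon)+\sum_i[-\epsilon b_{ik}]_+\Delta_i .\]
\end{lemma}

\begin{proof}
First let $y_i\ne y_k^{\pm1}$, and choose $\epsilon$ with $\epsilon b_{ki}\le0$. We claim that $v_i(1+y_k^\epsilon)=0$. If $b_{ki}\ne0$, this holds because $v_i(y_k^\epsilon)=-\epsilon b_{ki}h_i>0$. If $b_{ki}=0$, it holds because $1+y_k$ and $1+y_i$ are non-associated primes of $\mu_{y_i}^{h_i}L$. Now $y_i'=\tau_\epsilon(y_i)$, so
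\[v_i(\tau_\epsilon a)=v_i(a)=h_i\langle y_i',\tau_\epsilon a\rangle\qquad(a\in L^\times).\]
Also, $y_i'/y_i=(1+y_k^\epsilon)^{-b_{ki}}$ has residue $1$ at $v_i$. Theorem~\ref{thm:primes} gives $v_i=v_{L',y_i',h_i}$. The claim also shows that
\begin{equation}\label{eq:value}
v_i(1+y_k)=-h_i[-b_{ik}]_+ .
\end{equation}

Next put $u_{\pm h}=v_{L,y_k^{\pm1},h}$ for $h\ge0$. Then $v_{L',y_k,h}=u_{1+h}$ and $v_{L',y_k^{-1},h}=u_{1-h}$, and $\XX(L)\setminus\{u_0\}=\XX(L')\setminus\{u_1\}$. Suppose that $y_k$ occurs $r$ times in $\Sigma$ and that $y_k^{-1}$ occurs $r'$ times. Then both $\DD(\Sigma)$ and $\DD(\Sigma')$ contain $u_h$ exactly for $-r'\le h\le r$. Every index $i\ne k$ keeps its valuation and its divisor $\Delta_i$, while
\[\Delta_k=u_1+\dots+u_r,\qquad\Delta_k'=u_0+\dots+u_{-r'} .\]
Since $u_h(1+y_k)=1$ for all $h$, this and \eqref{eq:value} prove the formula for $\epsilon=1$. The case $\epsilon=-1$ follows from \eqref{eq:divunit} with $a=y_k$.
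\end{proof}

We compare $\Sigma$ with the cluster algebra with principal coefficients of the matrix $(b_{ij})$. Let $x_i$, for $i\in I$, be indeterminates over $F$. Let $\mathcal G$ be the group of elements $fx^m$ with $f\in F^\times$ and $m\in\ZZ^I$, and call $m$ the degree of $fx^m$. Consider the subgroup
\[\Xi=\Bigl\{\,a\prod_ix_i^{-\langle y_i,a\rangle}\Bigm|a\in L^\times\Bigr\}.\]
Let $\sigma$ be the specialization $X_i\mapsto x_i$, $Y_k\mapsto y_k\prod_ix_i^{-b_{ik}}\in\Xi$. We put $x_{i;s}=\sigma(X_{i;s})$, and we let $\Gamma_s$ be the group generated by $\Xi$ and the $x_{i;s}$.

\begin{lemma}\label{lem:lift}
For every sequence $s$, the $x_{i;s}$ lie in $\mathcal G$, their degrees form a basis of $\ZZ^I$, and $\sigma(\hat Y_{i;s})=y_{i;s}$. Moreover, $\Gamma_s$ is the group of units of $L_s[x_{i;s}^{\pm1}\mid i\in I]$. In particular, $\Gamma_s\cap F=L_s^\times$.
\end{lemma}

\begin{proof}
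We prove the first sentence by induction on the length of $s$, together with the equality
\[\Xi=\Bigl\{\,a\prod_ix_{i;s}^{-\langle y_{i;s},a\rangle}\Bigm|a\in L_s^\times\Bigr\},\]
which implies the remaining statements. Consider one mutation at $k$, and drop $s$. By Theorem~\ref{thm:cluster}(2) and \eqref{eq:ymut}, we have $\sigma(\hat Y_i')=y_i'$ and
\begin{equation}\label{eq:exchange}
x_kx_k'=(1+y_k^\epsilon)\prod_ix_i^{[-\epsilon b_{ik}]_+}
\end{equation}
for some sign $\epsilon$. So $x_k'\in\mathcal G$, and the new degrees form a basis because $b_{kk}=0$. For a unit $a$ of the old chart we have $\langle y_k',\tau_\epsilon a\rangle=-\langle y_k,a\rangle$ and, for $i\ne k$,
\[\langle y_i',\tau_\epsilon a\rangle=\langle y_i,a\rangle+[-\epsilon b_{ik}]_+\langle y_k,a\rangle .\]
Together with \eqref{eq:exchange}, this gives
\[\tau_\epsilon(a)\prod_i(x_i')^{-\langle y_i',\tau_\epsilon a\rangle}=a\prod_ix_i^{-\langle y_i,a\rangle}.\qedhere\]
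\end{proof}

\begin{lemma}\label{lem:nocancel}
If $X$ is a cluster variable with $\sigma(X)\in\Gamma_s$, then $X$ is one of the $X_{i;s}$.
\end{lemma}

\begin{proof}
Choose an injective homomorphism $u\colon\Gamma_s/K^\times\to\mathbb R$, and extend it to a monomial valuation of the quotient field of $L_s[x_{i;s}^{\pm1}]$. Give each of the variables $Y_i$ and $X_{i;s}$ the value of its image under $\sigma$ as its weight. We claim the following for every sequence $s'$. The valuation $u$ is injective on $\Gamma_{s'}/K^\times$. Further, the expansion of $X_{i;s'}$ in the cluster $s$ has exactly one term of lowest weight, and this weight is $u(x_{i;s'})$.

The claim holds for $s'=s$, and we show that it survives a mutation at $k$. The images under $\sigma$ of the two monomials in the exchange relation have quotient $y_{k;s'}^{\pm1}\in\Gamma_{s'}\setminus K^\times$. So their values differ. Hence the lowest part of $X_kX_k'$ is the lowest part of one of these monomials, which gives the assertion on $X_k'$. That monomial does not involve $X_k$, so the group $u(\Gamma_{s'})$ does not change. Comparing ranks shows that $u$ remains injective.

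Now apply the claim to the homomorphisms $u$ and $-u$. As $\sigma(X)\in\Gamma_s$, the lowest and the highest weight in the expansion of $X$ both equal $u(\sigma X)$. So this expansion has a single term, and Theorem~\ref{thm:cluster}(3) applies.
\end{proof}

Let $\phi\in\Symp_d(K)$. Every valuation in $\XX(\phi L_0)\setminus\XX(L_0)$ is non-zero on one of the $z_i$, so there are only finitely many of them. By Theorem~\ref{thm:primes}, there is a smallest seed $\Sigma(\phi)$ on $L_0$ with $\XX(\phi L_0)\subseteq\DD(\Sigma(\phi))$.

\begin{theorem}\label{thm:criterion}
Let $\Sigma$ be a seed on a chart $L$, and let $L'$ be a chart with $\XX(L')\subseteq\DD(\Sigma)$. Then $L'$ can be reached from $L$ by mutations at arbitrary primitive units if and only if $L'$ is a cluster chart of $\Sigma$.

In particular, $\phi\in\Mut_d(K)$ if and only if $\phi(L_0)$ is a cluster chart of $\Sigma(\phi)$.
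\end{theorem}

\begin{proof}
One implication is trivial. Suppose that $L'$ can be reached from $L$.

We first find a seed $\tilde\Sigma\supseteq\Sigma$ on $L$ from which a sequence of admissible mutations leads to $L'$. Assume that this has been done for a chart $L_1$, and let the next chart be $\mu_yL_1$. If the pair $(y,1)$ occurs in the current seed on $L_1$, we mutate at its index. Otherwise we adjoin this pair to the current seed and run the earlier mutations backwards. They remain admissible, and they act on the old pairs as before. So they lead to a larger seed on $L$, and we are in the first case.

Let $\tilde I\supseteq I$ index $\tilde\Sigma$, and let $s$ be the admissible sequence with $L_s=L'$. We apply the preceding lemmas to $\tilde\Sigma$. Extend $\divi$ to $\mathcal G$ by $\divi x_i=\Delta_i$. Lemma~\ref{lem:divisors} and \eqref{eq:exchange} give $\divi x_{i;s}=\Delta_{i;s}$, and this divisor involves no element of $\XX(L')$.

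Let $j\in\tilde I\setminus I$. Since $\Sigma$ is a seed, it contains no pair $(y_j,h)$ with $h\ge h_j$. Hence $\Delta_j$ involves no element of $\DD(\Sigma)$, and therefore none of $\XX(L')$. By Lemma~\ref{lem:lift} we can write
\[x_j=f\prod_ix_{i;s}^{m_i},\qquad f\in F^\times .\]
Taking divisors, we see that $v(f)=0$ for all $v\in\XX(L')$. So $f$ is a unit of the factorial domain $L'$, and $x_j\in\Gamma_s$. By Lemma~\ref{lem:nocancel}, the variable $X_j$ belongs to the cluster $s$.

By Theorem~\ref{thm:cluster}(4), the initial cluster is joined to the cluster $s$ through clusters that contain all the $X_j$ with $j\in\tilde I\setminus I$. Such a path mutates only at indices in $I$. So there is a sequence $s'$ in $I$ with the same set of cluster variables as $s$. Then $\Gamma_{s'}=\Gamma_s$, and Lemma~\ref{lem:lift} gives $L'=L_{s'}$. This is a cluster chart of $\Sigma$.
\end{proof}

We regard $\Symp_d(K)$ as the subgroup of $\Symp_{d+1}(K)$ that acts on the first $2d$ variables and fixes the last two.

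\begin{corollary}
For every $d\ge1$, we have $\Mut_{d+1}(K)\cap\Symp_d(K)=\Mut_d(K)$.
\end{corollary}

\begin{proof}
Let $\phi\in\Symp_d(K)$. For a chart $L$ in $2d$ variables, write $L^+=L[p_{d+1}^{\pm1},q_{d+1}^{\pm1}]$. A height-1 prime of $(\phi L_0)^+$ either is extended from $\phi L_0$, or its valuation vanishes on $F^\times$ and on $p_{d+1},q_{d+1}$. By Theorem~\ref{thm:primes}, the seed of $\phi$ in $2d+2$ variables therefore consists of the same pairs as $\Sigma(\phi)$. Its cluster charts are the rings $L_s^+$, where $L_s$ is a cluster chart of $\Sigma(\phi)$. Since $L^+\cap F=L$, the claim follows from Theorem~\ref{thm:criterion}.
\end{proof}

\end{document}
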